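\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\de}{\partial}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\deff}{\textbf}

\title{Fillable Legendrian knots without decomposable fillings}
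\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\ge 2$ we construct a Legendrian knot in the standard contact 3-sphere that bounds an exact Lagrangian surface of genus $g$ in the 4-ball, but bounds no orientable decomposable Lagrangian surface. In particular, exact Lagrangian fillings need not be decomposable. The obstruction comes from microlocal sheaves of infinite rank.
\end{abstract}

\maketitle

\section{Introduction}

Heegaard Floer homology provides several invariants of a Legendrian knot in $(S^3,\xi_{\rm st})$: the grid invariants $\lambda_\pm$ \cite{OST}, the invariants $\widehat{\cL}$ and $\cL^-$ \cite{LOSS}, and the sutured class $EH$ \cite{HKM}. They were compared in \cite{SV,BVV,Go}, and turned out to carry essentially the same information. One of their main uses is to obstruct Lagrangian cobordisms \cite{GJ,BLW}.

The obstruction of Baldwin, Lidman and Wong \cite{BLW}, like many computations in the subject, is established one elementary piece at a time. It applies to the \emph{decomposable} cobordisms of Chantraine \cite{Ch2} and Ekholm, Honda and K\'alm\'an \cite{EHK}, which are built from Legendrian isotopies, births of standard unknots and saddles. How much is lost by this restriction has been asked since the notion was introduced (see also the survey \cite{B+}). Is every exact Lagrangian filling decomposable? Failing this, does every fillable Legendrian knot have \emph{some} decomposable filling?

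Non-decomposable cobordisms with non-empty negative end are known: examples include the caps of Lin \cite{Lin} and the concordances of Dimitroglou Rizell and Golovko \cite{DG} and of Golovko \cite{Gol}. They are recognised through smooth topology, starting from the fact that a decomposable cobordism has no local maxima. This fact says nothing about fillings, which are always smoothly isotopic to quasipositive, hence ribbon, surfaces \cite{BO,CGHS}. There are also results in the positive direction: Breen \cite{Br} showed that regular slice discs become decomposable after stabilisation.

We answer both questions in the negative.

\begin{thm}\label{mainthm}
For every $g\ge2$ there is a Legendrian knot $\Lambda_g$ in $(S^3,\xi_{\rm st})$ such that:
\begin{itemize}
\item[(i)] $\Lambda_g$ bounds an oriented exact Lagrangian surface of genus $g$ in $B^4$;
\item[(ii)] $\Lambda_g$ has no orientable decomposable filling.
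\end{itemize}
\end{thm}

No assumption on the Maslov class is made in (ii). The Heegaard Floer obstructions vanish for $\Lambda_g$ (Remark \ref{floer}). We don't know whether there are examples of genus $0$ or $1$.

Here is the idea. We find a Lagrangian twice-punctured torus $F\subset B^4$ and three curves $\gamma_1,\gamma_2,\gamma_3\subset F$ bounding Lagrangian discs, such that $2\gamma_1+3\gamma_2+7\gamma_3$ is homologous to one boundary component. The cocore of the topmost saddle of a decomposable filling has to cross each such curve non-negatively. An arc meets a boundary class at most once algebraically, so it can only do so if all three intersection numbers vanish, and the same then goes for all later saddles. This rules out one filling. To rule out all of them, we add to $\de F$ the boundaries of many small discs transverse to the three Lagrangian discs, and join everything into a knot by stabilised bands. These extra discs force any decomposable filling to carry the same sheaves as the given one.

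Attaching handles to $T^*F$ along co-oriented curves, and describing the result by sheaves on $F$, is due to Shende, Treumann and Williams \cite{STW}. Our three curves are one of their mutations away from a Hopf plumbing; fillings obtained by mutation are studied by Casals and Gao \cite{CG}. The behaviour of sheaves under a saddle is a special case of the cobordism functor of Li \cite{Li}.

\vskip 0.2cm

{\bf Organisation}. Section \ref{sheaves} collects what we need about microlocal sheaves, and translates decomposability into their language. The knots $\Lambda_g$ and their fillings are constructed in Section \ref{knots}, where we also describe their sheaves. In Section \ref{last} we prove that they have no decomposable fillings.

\section{Sheaves and elementary cobordisms}\label{sheaves}

\subsection{Decomposable fillings}

Legendrian links are oriented, and are drawn by their fronts in $\R^3\subset S^3$. A \deff{filling} of $\Lambda$ is a compact oriented Lagrangian surface $G\subset B^4$ with boundary $\Lambda$, conical near the boundary, on which the Liouville form has a primitive vanishing near the boundary. If $\Lambda$ is a knot, then $tb(\Lambda)=-\chi(G)$ and $r(\Lambda)=0$ \cite{Ch1}.

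\begin{defn}[\cite{Ch2,EHK}]
A filling is \deff{decomposable} if it is a concatenation of elementary cobordisms. Read from the top down, these are:
\begin{itemize}
\item the trace of a Legendrian isotopy;
\item a \deff{minimum}, which deletes a split unknot with $tb=-1$;
\item a \deff{saddle}, which \deff{pinches} two adjacent, oppositely oriented, parallel strands of the front, replacing them by two cusps that face each other.
\end{itemize}
\end{defn}

\subsection{The sheaf package}

We work over $\F=\F_2$. All complexes are 2-periodic, that is, they are dg modules over $\F[u^{\pm1}]$ with $|u|=2$, and \emph{no finiteness condition} is imposed on them (see \cite{RS} for the foundations in this generality). Categories are dg categories, fibre products are homotopy fibre products, and isomorphism means quasi-isomorphism. We write $\Hom^0$ and $\Hom^1$ for the even and odd cohomology of a morphism complex, $\Vect$ for the category of complexes, and $\Loc(S)$ for the category of local systems of complexes on $S$. If $S$ is homotopy equivalent to a connected graph, local systems with even stalks are just representations of $\pi_1(S)$.

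Let $\Sh(\Lambda)$ be the category of compactly supported sheaves on the front plane whose microsupport at infinity lies in $\Lambda$. We use the following facts from \cite[Sections 3--5]{STZ}; the third rests on \cite{GKS}.

\begin{itemize}
\item[(S1)] A sheaf gives a complex for each region of the front, and an upward map across each arc. The composite along a vertical segment doesn't change when the segment moves with its endpoints off the front. Near two parallel strands sheaves are diagrams $A_0\to A_1\to A_2$; near a cusp they are the diagrams whose composite is an isomorphism.
\item[(S2)] The \deff{microstalk} $\mu_p\cF$ at $p\in\Lambda$ is the cone of the upward map at $p$, shifted by one on arcs oriented to the left. Microstalks commute with cones and direct sums, and form a local system $\mu\cF$ on $\Lambda$. If $\mu\cF$ vanishes on a component, $\cF$ has microsupport in the other components.
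\item[(S3)] A Legendrian isotopy induces an equivalence that commutes with $\mu$.
\item[(S4)] For the unknot $U$ with $tb=-1$, the microstalk is an equivalence $\Sh(U)\to\Vect$, and $\mu\cF$ is constant. For a split union, $\Sh(\Lambda\sqcup U)=\Sh(\Lambda)\times\Sh(U)$.
\end{itemize}

\subsection{Saddles}

\begin{lemma}[cf.\ \cite{Li}]\label{pinch}
Suppose that $\Lambda_-$ is obtained from $\Lambda_+$ by a pinch, and let $p,q$ be points on the lower and the upper strand. There is a natural transformation $b:\mu_q\to\mu_p$ on $\Sh(\Lambda_+)$ with the following property. The full subcategory where $b$ is invertible is equivalent to the category of pairs $(\cF,\varphi)$, where $\cF\in\Sh(\Lambda_-)$ and $\varphi$ is an isomorphism between the microstalks of $\cF$ at the two new cusps. The local system of microstalks on $\Lambda_+$ is obtained from $\mu\cF$ by gluing along the band with $\varphi$.
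\end{lemma}

\begin{proof}
Take a rectangle $B$ around the pinch. Sheaves on $B$ for $\Lambda_+$ are diagrams $A_0\to A_1\to A_2$. Let $b$ be the connecting map of the triangle
\[\Cone(A_0\to A_1)\longrightarrow\Cone(A_0\to A_2)\longrightarrow\Cone(A_1\to A_2).\]
It is even as a map $\mu_q\to\mu_p$, because the strands have opposite orientations, and it is invertible exactly when $A_0\to A_2$ is.

Diagrams with invertible composite are retractions, so they split naturally. They form the category $\Vect^2$, where $(A,W)$ stands for the sum of the constant sheaf $A$ on $B$ and the constant sheaf $W$ on the half-open strip between the strands. For the same reason, sheaves on $B$ for $\Lambda_-$ form the category $\Vect^3$, where $(A,W',W'')$ stands for the sum of constant sheaves on $B$ and on the two wedges.

So an object of the first category is an object of the second together with an isomorphism $W'\cong W''$. This identification commutes with restriction to a collar of $\de B$, where the two fronts agree. The lemma follows by gluing with the outside of $B$.
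\end{proof}

Suppose that a front has two facing cusps, with orientations allowing them to come from a pinch. Join them by an arc containing a zigzag, and replace the cusps and the arc by two nearby vertical translates of the arc. We call this attaching a \deff{zigzag band}. Pinching the band next to the zigzag gives back the original link, up to Legendrian isotopy, so the two links are related by an exact cobordism with one saddle. After a Legendrian isotopy, such a band can be attached between any two points of a link, compatibly with the orientation.

The next lemma is a doubled version of the vanishing of sheaves on stabilised knots \cite{STZ}.

\begin{lemma}\label{zigzag}
For the pinch of a zigzag band, $b$ is invertible on every object of $\Sh(\Lambda_+)$.
\end{lemma}

\begin{proof}
Take a vertical line meeting all three layers of the zigzag, and let $f_1,f_2,f_3$ be the upward maps across the three doubled strands. A segment crossing two consecutive layers can be slid past the doubled cusp where they meet, after which it is disjoint from the front. By (S1), $f_2f_1$ and $f_3f_2$ are isomorphisms. Hence so is $f_2$, and then so are $f_1$ and $f_3$. By (S1) again, one of these two is the map $A_0\to A_2$ at the pinch.
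\end{proof}

We can now state the only consequence of decomposability that we use.

\begin{prop}\label{chain}
Let $G$ be a decomposable filling of a knot $\Lambda$, and let $V:\Sh(\Lambda)\to\Vect$ be the microstalk at a base point. There are full subcategories
\[\Sh(\Lambda)=\cS_0\supset\cS_1\supset\dots\supset\cS_r,\]
closed under cones and direct sums, and natural endomorphisms $b_l$ of $V|_{\cS_{l-1}}$, such that:
\begin{itemize}
\item[(i)] $\cS_l$ consists of the objects of $\cS_{l-1}$ on which $b_l$ is invertible;
\item[(ii)] there is an equivalence $\iota:\Loc(G)\to\cS_r$ with $\mu(\iota\rho)=\rho|_{\de G}$, naturally in $\rho$.
\end{itemize}
\end{prop}

\begin{proof}
Cut $G$ between two elementary pieces, along a link $\Lambda'$, and let $\Sigma$ be the part above the cut. It is connected, since there are no maxima and $\Lambda$ is a knot. Consider
\[\cS(\Sigma)=\Sh(\Lambda')\times_{\Loc(\Lambda')}\Loc(\Sigma).\]
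This is $\Sh(\Lambda)$ when the cut is at the top, and $\Loc(G)$ when it is at the bottom.

By (S3) and (S4), lowering the cut past an isotopy or a minimum doesn't change $\cS(\Sigma)$. A saddle cobordism retracts onto the union of its lower end and an arc joining the two cusps. By Lemma \ref{pinch}, lowering the cut past a saddle therefore replaces $\cS(\Sigma)$ by the full subcategory where $b:\mu_q\to\mu_p$ is invertible. Paths in $\Sigma$ identify $\mu_p$ and $\mu_q$ with $V$, and turn $b$ into an endomorphism of $V$. None of these steps changes the local system on $\Lambda$. Finally, the invertibility of $b$ is preserved by cones and direct sums.
\end{proof}

\subsection{Skeleta}

The \deff{relative skeleton} $\mathfrak c(X,\Lambda)$ of a Weinstein domain $X$ and a Legendrian link $\Lambda\subset\de X$ is the union of the skeleton of $X$ and the Liouville cone over $\Lambda$. Given a stable polarisation of $X$, it carries a sheaf of categories of microsheaves \cite{NS}, whose global sections we call $\msh(X,\Lambda)$.

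Ganatra, Pardon and Shende \cite[Theorem 1.4]{GPS} identify $\msh(X,\Lambda)$ with the category of modules over the partially wrapped Fukaya category of $(X,\Lambda)$, so that microstalks along $\Lambda$ correspond to linking discs. In particular, this category is invariant under Weinstein homotopy; see also \cite{NS}. The theorem requires the relative skeleton to be subanalytic and to have a cocore at each smooth point. Ours will be unions of zero sections and of conormals to curves and points, with cotangent fibres and linking discs as cocores.

The standard ball can be presented as the cotangent bundle of a disc, in which case $\msh(B^4,\Lambda)=\Sh(\Lambda)$, and its stable polarisation is unique up to homotopy. Extending coefficients to $\F[u^{\pm1}]$, we obtain the statement we need.

\begin{thm}[\cite{GPS,NS}]\label{transfer}
Let $(X,\Lambda)$ be as above, with $X$ deformation equivalent to the standard ball, and view $\Lambda$ as a link in $\R^3\subset S^3$. There is an equivalence $\msh(X,\Lambda)\simeq\Sh(\Lambda)$ that identifies, up to shift, the microstalk functors at corresponding points of $\Lambda$.
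\end{thm}

\section{A family of fillable knots}\label{knots}

\subsection{A Weinstein ball}

On $T^2=\R^2/\Z^2$ consider the points $P=(0,0)$ and $Q=(0,1/2)$, and the circle-valued functions
\[\ell_1=y,\qquad \ell_2=4y-7x,\qquad \ell_3=3x-2y.\]
Note that $2\ell_1+3\ell_2+7\ell_3=0$. Define three simple closed curves
\[\gamma_1=\{\ell_1=3/4\},\qquad\gamma_2=\{\ell_2=1/2\},\qquad\gamma_3=\{\ell_3=1/2\},\]
and co-orient $\gamma_i$ by $d\ell_i$. Let $F$ be $T^2$ minus two small discs around $P$ and $Q$. The segment $\{0\}\times[0,1/2]$ meets $F$ in an arc $\eta$, going from a point $*_0$ near $P$ to a point $*_1$ near $Q$. For a path $\alpha$ with endpoints in $\{*_0,*_1\}$, let $n_i(\alpha)$ be its algebraic intersection number with $\gamma_i$.

\begin{lemma}\label{237}
\begin{itemize}
\item[(i)] The number $2n_1(\alpha)+3n_2(\alpha)+7n_3(\alpha)$ is $0$ if $\alpha$ is closed, and $-1$ if $\alpha$ goes from $*_0$ to $*_1$.
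\item[(ii)] Each component of $F\setminus(\gamma_2\cup\gamma_3)$ contains a component of $\de F$.
\end{itemize}
\end{lemma}

\begin{proof}
For a loop, $n_i(\alpha)=\int_\alpha d\ell_i$, while $(n_1,n_2,n_3)(\eta)=(0,2,-1)$. This gives (i).

The map $(\ell_2,\ell_3):T^2\to T^2$ is a double cover, and the preimage of the origin is $\{P,Q\}$. The complement of $\gamma_2\cup\gamma_3$ is the preimage of an open square centred at the origin, which gives (ii).
\end{proof}

Let $X_0$ be the disc cotangent bundle of $F$ with rounded corners, with the Liouville vector field modified near $\de F$, in the usual way, so as to point outwards. The zero section $F$ has Legendrian boundary, and is the relative skeleton of $(X_0,\de F)$. The positive conormal lifts of the $\gamma_i$ are three disjoint Legendrian knots in $\de X_0$. Let $X$ be obtained by attaching Weinstein handles $h_1,h_2,h_3$ along them. The core of $h_i$, extended by the positive conormal half-cylinder of $\gamma_i$, is a Lagrangian disc $D_i$ with boundary $\gamma_i$.

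\begin{prop}\label{ball}
$X$ is deformation equivalent to the standard ball, and the belt circle of $h_1$ is unknotted in $\de X=S^3$.
\end{prop}

\begin{proof}
Identify $X_0$ with $F\times D^2$ using the flat structure. The contact form on $F\times S^1$ is $\alpha=\cos\theta\,dx+\sin\theta\,dy$, and the lift of $\gamma_i$ is $\gamma_i\times\{\theta_i\}$, where $\theta_i\in(0,2\pi)$ is the argument of $d\ell_i$. The contact planes are transverse to the fibres $F\times\{\theta\}$, so contact and fibre framings agree. Thus $X$ is smoothly a Lefschetz fibration with fibre $F$ and vanishing cycles $\gamma_i$ \cite[Section 8.2]{GS}.

We have $\alpha\wedge d\alpha=-dx\wedge dy\wedge d\theta$. If $F$ is oriented by $dx\wedge dy$, the positive direction around the base is therefore that of decreasing $\theta$. Since $\theta_3>\theta_2>\theta_1$, the vanishing cycles come in the order $\gamma_3,\gamma_2,\gamma_1$. A Hurwitz move, which doesn't involve $h_1$, changes this sequence to $\delta,\gamma_3,\gamma_1$, where $\delta=\tau^{-1}(\gamma_2)$ and $\tau$ is the right-handed Dehn twist along $\gamma_3$.

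The curve $\gamma_3$ has direction $v=(2,3)$, and both $P$ and $Q$ lie on the parallel curve $\{\ell_3=0\}$. Relative to $P$ and $Q$, the twist $\tau$ is thus isotopic to the linear map $w\mapsto w+\det(v,w)\,v$, which fixes that curve pointwise. The direction of $\gamma_2$ is $(4,7)$, so $\delta$ is a closed geodesic with direction $(4,7)-2(2,3)=(0,1)$ that misses $P$ and $Q$.

The arc $\eta$ meets $\gamma_3$ once, and misses $\delta$ and $\gamma_1$. Hence the handle along $\gamma_3$ cancels the 1-handle with cocore $\eta\times D^2$, leaving the fibration on $F$ cut along $\eta$ with vanishing cycles $\delta,\gamma_1$. Likewise, the arc $\{y=0\}$ meets $\delta$ once and misses $\gamma_1$, so the handle along $\delta$ cancels. What remains is the fibration whose fibre is an annulus and whose only vanishing cycle is its core $\gamma_1$. This is $B^4$, and the belt circle of its 2-handle is the core of a Hopf band, hence unknotted.

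Finally, every Weinstein filling of $S^3$ is deformation equivalent to the standard ball \cite[Chapter 16]{CE}.
\end{proof}

\subsection{The knots}

Fix $g\ge2$. Choose the Liouville form on $h_i$ to be the canonical form of $T^*D_i$ near the centre of $D_i$, and mark $4g+1$ points there, for each $i$. The cotangent fibres at the marked points $p_j$ are disjoint Lagrangian discs, all parallel to cocores and disjoint from $F$. Call $K_j$ their Legendrian boundaries, and let
\[\Lambda^+=\de F\cup\bigcup_j K_j.\]
We index the components of $\Lambda^+$ by a set $J$, reserving $0,1\in J$ for the components of $\de F$ through $*_0,*_1$. The Liouville form vanishes on $F$ and on the fibres. By Proposition \ref{ball}, $\Lambda^+$ is a link in $(S^3,\xi_{\rm st})$ filled by $F$ and $|J|-2$ discs. We orient it as the boundary of this filling.

Pick a short arc $\sigma_j$ on each component, with $*_0\in\sigma_0$ and $*_1\in\sigma_1$. Attach a zigzag band from $\sigma_0$ to $\sigma_j$ for each $j\neq0$, obtaining a knot. Then attach $2g-4$ more zigzag bands from $\sigma_0$ to itself, in $g-2$ separate interlaced pairs, so that the result is still a knot.

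\begin{defn}
$\Lambda_g$ is any Legendrian knot obtained in this way.
\end{defn}

\begin{proof}[Proof of Theorem \ref{mainthm}(i)]
Stack the saddle cobordisms on top of the filling of $\Lambda^+$. The result is a connected, oriented, exact filling of $\Lambda_g$, with Euler characteristic
\[-2+(|J|-2)-(|J|-1)-(2g-4)=1-2g.\qedhere\]
\end{proof}

\subsection{A few facts on $\Sh(\Lambda_g)$ and $\Sh(\Lambda^+)$}

Write $\mu_j$ for the microstalk functor of $\Sh(\Lambda^+)$ along $\sigma_j$. By Lemmas \ref{pinch} and \ref{zigzag}, an object of $\Sh(\Lambda_g)$ is a tuple
\begin{equation}\label{tuple}
M=\big(\cF,\ V,\ (\varphi_j)_{j\in J},\ (a_m)_{1\le m\le 2g-4}\big),
\end{equation}
where $\cF\in\Sh(\Lambda^+)$, the complex $V=V(M)$ is the microstalk of $M$ at a base point, the $\varphi_j:V\to\mu_j\cF$ are isomorphisms, and the $a_m$ are automorphisms of $V$. Setting $E=\Hom(V,V')$, the complex $\Hom(M,M')$ is the fibre of the map
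\begin{equation}\label{fibre}
\begin{gathered}
\Hom(\cF,\cF')\oplus E\longrightarrow E^J\oplus E^{2g-4},\\
(f,e)\longmapsto\big((\varphi_j'^{-1}\,\mu_j(f)\,\varphi_j-e)_j,\ (e\,a_m-a'_m\,e)_m\big).
\end{gathered}
\end{equation}
Let $t_j$ be the monodromy of $\mu\cF$ around the $j$-th component, transported to $V$ by $\varphi_j$. The monodromy of $\mu M$ around $\Lambda_g$ is a fixed word in the $t_j$ and the $a_m$.

Next we describe $\Sh(\Lambda^+)$ using Theorem \ref{transfer}. The relative skeleton of $(X,\Lambda^+)$ is the union of $F$, the discs $D_i$ and the marked fibres. It is covered by an open set lying in $T^*F$ and by three open sets lying in the $T^*D_i$, which overlap along the half-cylinders. As in \cite{STW}, an object $\cF$ is therefore given by:
\begin{itemize}
\item a sheaf $\cG$ on $F$, with microsupport in the union of the zero section and the positive conormals of the $\gamma_i$;
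\item for each $i$, a sheaf $\cT_i$ on $D_i$, locally constant away from the marked points;
\item for each $i$, an isomorphism between $\cT_i|_{\de D_i}$ and the local system of microstalks of $\cG$ along $\gamma_i$.
\end{itemize}
No twisting appears in the gluing, since rank-one local systems over $\F_2$ are trivial. Up to shifts, $\mu_0$ and $\mu_1$ are the stalks of $\cG$ at $*_0$ and $*_1$. If $p_j\in D_i$, there is, again up to a shift, an exact triangle
\begin{equation}\label{vanishing}
\mu_j\cF\longrightarrow(\cT_i)_{p_j}\longrightarrow T_i(\cF),
\end{equation}
where $T_i(\cF)$ is the stalk of $\cT_i$ at an unmarked point.

Let $C_j$ be the skyscraper sheaf at $p_j$, shifted so that $\mu_jC_j=\F$ is even. Its other microstalks vanish.

\begin{lemma}\label{detect}
Let $p_j\in D_i$. If $\mu_j:\Hom(\cF,C_j)\to(\mu_j\cF)^*$ is an isomorphism, then $T_i(\cF)=0$.
\end{lemma}

\begin{proof}
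Morphisms to a skyscraper are functionals on the stalk, so this map is dual to the first arrow of \eqref{vanishing}.
\end{proof}

\begin{lemma}\label{recognise}
Let $p_j\in D_i$, and suppose that $N\in\Sh(\Lambda^+)$ has $\mu_jN=\F$ and $\mu_lN=0$ for all $l\ne j$. If $i=1$, or if $T_1(N)=0$, then $N\cong C_j$.
\end{lemma}

\begin{proof}
If $i=1$, then $K_j$ is unknotted by Proposition \ref{ball}, and $tb(K_j)=-1$ because it bounds a Lagrangian disc. It is thus the standard unknot \cite{EF}. Both $N$ and $C_j$ lie in $\Sh(K_j)$ by (S2), and they are isomorphic by (S4).

If $T_1(N)=0$, the sheaf $\cG$ underlying $N$ has no microsupport along $\gamma_1$, so it is locally constant on $F\setminus(\gamma_2\cup\gamma_3)$. It vanishes near $\de F$, so by Lemma \ref{237}(ii) it vanishes on all of $F\setminus(\gamma_2\cup\gamma_3)$. Its microstalks along $\gamma_2$ and $\gamma_3$ are cones of maps between stalks on this set, so they vanish too. Hence $\cG=0$, and the $\cT_i$ are sums of skyscrapers. The microstalks of $N$ then show that $N\cong C_j$.
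\end{proof}

\section{Fillable \emph{vs} decomposably fillable}\label{last}

Suppose, by contradiction, that $\Lambda_g$ has a decomposable filling $G$, and let $\cS_l$, $b_l$ and $\iota$ be as in Proposition \ref{chain}. Since $\chi(G)=-tb(\Lambda_g)=1-2g$, the group $\pi=\pi_1(G)$ is free of rank $2g$. Let $R=\F[\pi]$.

For a representation $\rho$ of $\pi$, of any dimension, write $M_\rho=\iota(\rho)$, and let $\cF_\rho\in\Sh(\Lambda^+)$ be the first entry of the tuple \eqref{tuple}. We identify $V(M_\rho)$ and all the $\mu_j\cF_\rho$ with $\rho$. The trivial representation is denoted by $\F$.

\begin{lemma}\label{units}
Every natural automorphism of the functor $\rho\mapsto V(M_\rho)$ is given by the action of a unique element of $\pi$.
\end{lemma}

\begin{proof}
Evaluating on the regular representation shows that it is the action of a unique unit of $R$. As $\pi$ is free, the units of $\F_2[\pi]$ are the elements of $\pi$ \cite{Hi}.
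\end{proof}

In particular, the automorphisms $t_j$ and $a_m$ are given by elements of $\pi$, which we denote by the same letters. The class of $\de G$ is a word in these elements.

\subsection{Proof of Theorem \ref{mainthm}(ii)}

The argument has three steps.
\begin{enumerate}
\item We show that $t_j=1$ for most $j$, and use this to produce morphisms in $\Sh(\Lambda^+)$.
\item We deduce that $T_i(\cF_\rho)=0$ for all $i$ and $\rho$. This identifies the representations of $\pi$ with those of the fundamental group of the filling from Section \ref{knots}.
\item We exhibit three objects of $\Sh(\Lambda_g)$ that are not in $\cS_r$, but on which every $b_l$ has to be invertible.
\end{enumerate}

\begin{proof}
\textbf{Step 1.} We start with two consequences of the full faithfulness of $\iota$.

\begin{lemma}\label{inj}
For every $\rho$, a class in $\Hom^0(\cF_\rho,\cF_\F)$ is determined by its microstalks. Moreover, $\Hom^1(\cF_R,\cF_\F)=0$.
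\end{lemma}

\begin{proof}
Apply \eqref{fibre} to $M_\rho$ and $M_\F$, so that $E=\rho^*$ is even. If $f$ has vanishing microstalks, then $(f,0)$ lifts to $\Hom^0(M_\rho,M_\F)=\Hom_\pi(\rho,\F)$. The lift is zero on $V$, hence it is zero, and so is $f$. The same long exact sequence shows that $\Hom^1(\cF_R,\cF_\F)$ is a quotient of $\Hom^1(M_R,M_\F)=\mathrm{Ext}^1_R(R,\F)=0$.
\end{proof}

Given functionals $f=(f_j)\in(\rho^*)^J$, define an object $M^f$ as follows. Start with $M_\F\oplus M_\rho$, and precompose each $\varphi_j$ with the automorphism $(x,v)\mapsto(x+f_j(v),v)$ of $\F\oplus\rho$, leaving everything else unchanged. Then $M^f$ is an extension of $M_\rho$ by $M_\F$, so it lies in $\cS_r$. It therefore corresponds to a representation of $\pi$ on $\F\oplus\rho$, of the form
\[h\cdot(x,v)=(x+c^f_h(v),\,hv),\]
for a 1-cocycle $c^f:\pi\to\rho^*$. Computing $t_j$ and $a_m$ on $M^f$ directly from its definition, we find
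\begin{equation}\label{cocycle}
c^f_{t_j}=f_j\circ(1-t_j),\qquad c^f_{a_m}=0.
\end{equation}

\begin{lemma}\label{few}
There are at most $4g$ indices $j$ with $t_j\ne1$.
\end{lemma}

\begin{proof}
Let $d$ be the number of such indices. Choose a finite quotient $H$ of $\pi$ in which all these $t_j$ are nontrivial, and take $\rho=\F[H]$. Each of these $t_j$ permutes $H$ without fixed points, so $1-t_j$ has rank at least $|H|/2$. By \eqref{cocycle}, at least $2^{d|H|/2}$ distinct cocycles arise as $f$ varies. A cocycle is determined by its values on $2g$ generators, so there are only $2^{2g|H|}$ of them.
\end{proof}

\begin{lemma}\label{lift}
Suppose that $t_j=1$. For every $\rho$ and every $\lambda\in\rho^*$, there is a morphism $\cF_\rho\to\cF_\F$ whose microstalk is $\lambda$ at $j$ and zero at all other indices.
\end{lemma}

\begin{proof}
First let $\rho$ be the coinduced representation $I$, consisting of all functions $\pi\to\F$. Put $f_j=\lambda$, and $f_l=0$ for $l\neq j$. By \eqref{cocycle}, $c^f$ vanishes on all the $t_l$ and $a_m$, and hence on the class of $\de G$. The group of cocycles is $H^1(G,*;I^*)$, so $c^f$ comes from $H^1(G,\de G;I^*)$. By universal coefficients and Lefschetz duality,
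\[H^1(G,\de G;I^*)\cong H_1(G,\de G;I)^*\cong H^1(G;I)^*=0,\]
where the last group vanishes because $I$ is coinduced. Thus $c^f=0$.

The map $v\mapsto(0,v)$ is then equivariant, so it is induced by a morphism $M_I\to M^f$. The underlying morphism $\cF_I\to\cF_\F\oplus\cF_I$, followed by the projection onto $\cF_\F$, has microstalks $(f_l)_{l\in J}$, as required.

In general, $\lambda$ is the composite of the equivariant map $\rho\to I$, $v\mapsto(h\mapsto\lambda(hv))$, with evaluation at $1\in\pi$. We conclude by composing the corresponding morphisms.
\end{proof}

\vskip 0.3cm

\textbf{Step 2.} Each $D_i$ has $4g+1$ marked points. By Lemma \ref{few}, we can choose one of them, say $p_{j_i}$, with $t_{j_i}=1$.

Let $j=j_i$. By Lemmas \ref{lift} and \ref{inj}, $\cF_\F$ has an idempotent endomorphism whose microstalk is $1$ at $j$ and $0$ elsewhere. Idempotents split in the homotopy category of $\Sh(\Lambda^+)$, since it has infinite direct sums. We obtain a direct summand $N_j$ of $\cF_\F$ with $\mu_jN_j=\F$, and with $\mu_lN_j=0$ for $l\ne j$. The same two lemmas, applied with $\rho=R$, show that $\mu_j$ identifies $\Hom^0(\cF_R,N_j)$ with $R^*$, and that $\Hom^1(\cF_R,N_j)=0$. That is,
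\begin{equation}\label{orth}
\mu_j:\Hom(\cF_R,N_j)\longrightarrow(\mu_j\cF_R)^*\quad\text{is an isomorphism.}
\end{equation}

Take $i=1$. Lemma \ref{recognise} gives $N_{j_1}\cong C_{j_1}$, so $T_1(\cF_R)=0$ by \eqref{orth} and Lemma \ref{detect}. Since $R$ generates $\Loc(G)$ under cones and direct sums, $T_1$ vanishes on all of $\cS_r$. In particular it vanishes on $\cF_\F$, and on its summands $N_{j_2}$ and $N_{j_3}$. Lemma \ref{recognise} now applies to these two objects as well, and the same argument shows that $T_2$ and $T_3$ vanish on $\cS_r$. Hence
\begin{equation}\label{inD}
\cS_r\subset\cD:=\{M\in\Sh(\Lambda_g)\mid T_1(M)=T_2(M)=T_3(M)=0\},
\end{equation}
where $T_i(M)$ stands for $T_i$ of the underlying object of $\Sh(\Lambda^+)$.

For an object of $\cD$, the sheaf $\cG$ is a local system on $F$ and the $\cT_i$ are sums of skyscrapers, whose stalks are identified with $V$ by the $\varphi_j$. Since $M_\F\in\cD$, the shifts relating $\mu_0$ and $\mu_1$ to the stalks of $\cG$ agree, and we may assume that they are zero. An object of $\cD$ thus amounts to a local system on $F$, an isomorphism between its stalks at $*_0$ and $*_1$, and $2g-4$ automorphisms of this stalk. In other words,
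\[\cD\simeq\Loc(\Gamma),\qquad\Gamma=\big(F/(*_0\sim*_1)\big)\vee\bigvee_{2g-4}S^1,\]
with $V$ corresponding to the stalk at the wedge point. The group $\pi_1(\Gamma)$ is free of rank $2g$.

By \eqref{inD} and Lemma \ref{units}, there is a homomorphism $\psi:\pi_1(\Gamma)\to\pi$ such that $M_\rho$, as a local system on $\Gamma$, is $\psi^*\rho$. We claim that $\psi$ is an isomorphism. Let $H$ be its image and $\rho=\F[\pi/H]$. The trivial coset is a $\pi_1(\Gamma)$-invariant vector, so it defines a morphism $M_\F\to M_\rho$. As $\iota$ is fully faithful, this vector is $\pi$-invariant, and $H=\pi$. A surjection between free groups of the same finite rank is an isomorphism, which proves the claim.

Using Lemma \ref{units} once more, we obtain:

\begin{lemma}\label{holonomy}
Every representation of $\pi_1(\Gamma)$, viewed as an object of $\cD$, lies in $\cS_r$. For each $l$ there is an element $\beta_l\in\pi_1(\Gamma)$ such that $b_l$ acts on all these representations as $\beta_l$.
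\end{lemma}

\vskip 0.3cm

\textbf{Step 3.} Let $\widetilde\Gamma$ be the infinite cyclic cover of $\Gamma$ made of copies $F_c$ of $F$, for $c\in\Z$, where the point $*_1$ of $F_c$ is glued to the point $*_0$ of $F_{c+1}$, and the $2g-4$ circles lift to loops. For $h\in\pi_1(\Gamma)$, let $h_c$ be the lift that starts at the point $*_0$ of $F_c$. It ends at the point $*_0$ of $F_{c+w(h)}$, for some $w(h)\in\Z$. Let $n_i(h_c)$ be its intersection number with the copy of $\gamma_i$ in $F_0$.

The path $h_c$ crosses $F_0$ from $*_0$ to $*_1$ a net number of times equal to $0$ or $\pm1$, because $F_0$ separates the copies with negative index from those with positive index. By Lemma \ref{237}(i),
\begin{equation}\label{small}
\big|2n_1(h_c)+3n_2(h_c)+7n_3(h_c)\big|\le1.
\end{equation}

Fix $i\in\{1,2,3\}$. Let $\cG'_0$ be the local system on $F$ that is constant with stalk $\F[s^{\pm1}]$ on $F\setminus\gamma_i$, and whose parallel transport across $\gamma_i$, in the direction of the co-orientation, is multiplication by $s^\varepsilon$, with $\varepsilon=\pm1$. Let $\cG_0\subset\cG'_0$ be the subsheaf with stalk $\F[s]$ on $F\setminus\gamma_i$, and with the smaller of the two adjacent subspaces as stalk along $\gamma_i$.

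Near $\gamma_i$, the sheaf $\cG_0$ is the sum of a constant sheaf and of the rank-one constant sheaf on one open side of $\gamma_i$, extended by zero. Its microsupport is therefore the union of the zero section and one half of the conormal of $\gamma_i$. We choose $\varepsilon$ so that this is the positive half; the choice is the same for all three values of $i$. The microstalks of $\cG_0$ along $\gamma_i$ form a constant local system of rank one, which we extend to a constant sheaf on $D_i$.

For $c\ne0$, let $\cG_c\subset\cG_c'$ be the constant sheaves $\F[s]\subset\F[s^{\pm1}]$ on $F$. We now define an object $M_i\in\Sh(\Lambda_g)$ by the following data:
\begin{itemize}
\item $\cG=\bigoplus_c\cG_c$, and $V=\cG_{*_0}=\bigoplus_c\F[s]\,e_c$;
\item the stalk $\cG_{*_1}$ is identified with $V$ by sending the $c$-th summand to the $(c+1)$-st;
\item the sheaves on the three discs are the sums of skyscrapers with stalk $V$ at all marked points, plus the above constant sheaf on $D_i$;
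\item all the $a_m$ are the identity.
\end{itemize}
Define $M_i'$ in the same way, using the $\cG'_c$ and omitting the constant sheaf on $D_i$. Then $T_i(M_i)\neq0$, while $M'_i\in\cD$ is the representation
\begin{equation}\label{rep}
V(M_i')=\bigoplus_c\F[s^{\pm1}]\,e_c,\qquad h\cdot e_c=s^{\varepsilon n_i(h_c)}\,e_{c+w(h)}.
\end{equation}
The inclusions on $F$ and on the skyscrapers, together with the zero map on the constant sheaf on $D_i$, define a morphism $M_i\to M'_i$. It induces the inclusion $V(M_i)\subset V(M_i')$.

We show by induction on $l$ that $M_1,M_2,M_3\in\cS_l$. This is clear for $l=0$, so assume it for $l-1$, and put $h=\beta_l$. By Lemma \ref{holonomy}, $M_i'\in\cS_r\subset\cS_{l-1}$, and $b_l$ acts on $V(M'_i)$ as $h$. By naturality, $h$ preserves the subspace $V(M_i)$, and $b_l(M_i)$ is its restriction. From \eqref{rep} we get
\[\varepsilon\,n_i(h_c)\ge0\qquad\text{for all $c\in\Z$ and $i=1,2,3$.}\]
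Together with \eqref{small}, this forces $n_i(h_c)=0$ for all $c$ and $i$. So $h$ acts on $V(M_i)$ by permuting the $e_c$. Hence $b_l(M_i)$ is invertible, and $M_i\in\cS_l$.

It follows that $M_i\in\cS_r$. Since $T_i(M_i)\ne0$, this contradicts \eqref{inD}, and the proof is complete.
\end{proof}

\begin{rmk}\label{floer}
Heegaard Floer homology doesn't obstruct decomposable fillings of $\Lambda_g$. We have $tb(\Lambda_g)=2g-1$ and $r(\Lambda_g)=0$, so Plamenevskaya's inequality \cite{Pl} and the slice genus bound on $\tau$ give $\tau(\Lambda_g)=g$. The classes $\cL^-(\pm\Lambda_g)$ are non-torsion and have Alexander degree $g$, which is the highest degree of a non-torsion class (see \cite{LOSS,Go}). They are therefore not divisible by $U$, and $\widehat{\cL}(\pm\Lambda_g)\ne0$. So the hat invariants, whose vanishing is the obstruction in \cite{BLW}, are nonzero for both orientations.
\end{rmk}

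\end{document}
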